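\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb C\mathbb P}
\newcommand{\RP}{\mathbb R\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bK}{\mathbf K}
\newcommand{\bc}{\mathbf c}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{main}{Theorem}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\medskip \noindent {\bf Proof.}}{\hfill $\blacksquare$\par\medskip}

\begin{document}
\title{Zoll Metrics, Minimal Two-Spheres,\\ and Holomorphic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Twistor methods have been applied to two classical problems about the $2$-sphere
which appear to have nothing to do with each other. The first is to find all minimal
immersions of $S^2$ into round spheres. Calabi \cite{calabi} showed that these
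come from rational curves in spaces of isotropic subspaces, and
therefore occur in finite-dimensional algebraic families.

The second is to find all {\em Zoll metrics} on $S^2$, meaning those whose geodesics are
simple closed curves of one common length. Zoll \cite{zoll} found an
infinite-dimensional family of rotationally symmetric examples, and Guillemin \cite{guillzoll}
determined the possible directions of deformation of the round metric. LeBrun and Mason \cite{lmzoll}
then showed that every Zoll metric is encoded by holomorphic disks with boundary on a
totally real $\RP^2\subset\CP_2$. They could reverse this construction near the
standard $\RP^2$. Having obtained a completely global correspondence for
Lorentzian Einstein-Weyl spaces, they asked \cite{lmew} whether their earlier results
could be sharpened as well, and they later \cite{lmbranch} treated the open class of
{\em docile} embeddings. Bohr and Paternain \cite{bp} have recently extended the
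perturbative theory to magnetic flows. Each of these existence theorems requires
a hypothesis of symmetry, smallness, or transversality.

This article will show that the second problem is exactly the large-area limit of the
first. As a result, {\em every} Zoll metric on $S^2$ is a limit of explicit rational
metrics, and every metric which is such a limit is Zoll.

To write these metrics down, we recall Calabi's construction. Give $\CC^{2m+1}$ its
complex-bilinear dot product, to which $\perp$ will refer. Let $V$ be an isotropic rank-$m$
subbundle of the trivial bundle $\CP_1\times \CC^{2m+1}$ whose local sections satisfy
\begin{equation}\label{horiz}
\partial_{\bar z}V\subset V,\qquad \partial_zV\subset V^\perp .
\end{equation}
Write $V^\perp=V\oplus\CC\phi$, with $\phi$ a real unit vector. The first condition
gives $\phi_{\bar z}\in V$, so $\phi:\CP_1\to S^{2m}$ is conformal. The second puts the real
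vector $\phi_{z\bar z}$ in $V^\perp$, hence in $\RR\phi$, so $\phi$ is harmonic.
The induced metric is $2\,\partial_z\partial_{\bar z}\log D\,|dz|^2$, where $D$ is the
Hermitian Gram determinant of a holomorphic frame of $V$.

Now take a unitary basis $e_0,\dots,e_{2m}$ with $e_j\cdot e_k=(-1)^j\delta_{j+k,2m}$, and set
$$\bc(z)=\sum_{k=0}^{2m}\binom{2m}{k}^{1/2}z^ke_k,\qquad\mbox{so that}\qquad
\bc(z)\cdot\bc(w)=(z-w)^{2m}.$$
For $T\in SO(2m+1,\CC)$, the span of $T\bc,T\bc',\dots,T\bc^{(m-1)}$ is isotropic and satisfies
(\ref{horiz}). The resulting minimal immersion has area $2\pi m(m+1)$. Rescaled
to area $4\pi$, its metric is
$$g_T=\frac{4}{m(m+1)}\;\partial_z\partial_{\bar z}\log\det
\Big[\partial_z^j\partial_{\bar z}^k\,|T\bc(z)|^2\Big]_{j,k=0}^{m-1}\;|dz|^2 .$$

\begin{main}
Let $g$ be a smooth Riemannian metric of area $4\pi$ on $S^2$, and identify $(S^2,g)$
conformally with $\CP_1$. The following are equivalent:
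\begin{itemize}
\item[\rm(a)] $g$ is a Zoll metric;
\item[\rm(b)] $g$ is a $C^\infty$ limit of constant multiples of metrics induced by minimal
immersions of $S^2$ into unit spheres, of arbitrary dimensions, with areas tending to infinity;
\item[\rm(c)] there are matrices $T_m\in SO(2m+1,\CC)$, $m=1,2,\dots$, such that
$g_{T_m}=g+O(m^{-2})$ in every $C^k$ norm.
\end{itemize}
\end{main}
The model case is $T_m=1$, where $g_{T_m}$ is round and the immersion is given by the
spherical harmonics of degree $m$. Since the metrics induced by minimal immersions into
spheres are the critical metrics of Laplace eigenvalues at fixed area \cite{esi}, the theorem
also identifies the smooth high-eigenvalue limits of these critical metrics on $S^2$.

Einstein-Weyl geometry explains why one might expect such a result. Replacing the
$m\times m$ determinant above by its $(m-k)\times(m-k)$ analogue gives a chain of
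metrics obeying the Toda equations; cf.\ \cite{bjrw}. With $t=k/m$, the formal limit of these
equations is $\partial_t^2g_t=-2\operatorname{Ric}(g_t)$. This is the $SU(\infty)$ Toda equation, whose solutions
make $g_t-dt^2$ an Einstein-Weyl space \cite{ward}. Thus Calabi's spheres resemble discrete
Einstein-Weyl space-times, with $g_T$ sitting at a moment of time symmetry, and this is
the role played by Zoll surfaces in \cite{lmbranch}. We use this picture only
as motivation.

The closest earlier work is that of Zelditch \cite{zeldeg,zelfine}, who studied the
spectral clusters of a Zoll surface and the maps they define. He found these
maps to be asymptotically minimal under the hypothesis that each cluster is a single eigenvalue.
Here we make no such hypothesis, and we obtain exactly minimal surfaces. Our plan of
first solving to all orders, and then correcting by means of polynomial bounds, is
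modeled on Donaldson's construction of balanced metrics \cite{don}.

We have already seen that (c) implies (b). We will next show that (b) implies (a), and then
turn to the harder fact that (a) implies (c).

\bigskip

Write $M=S^2$, let $d\mu$ be the area form of $g$, and let $\Delta=\operatorname{div}\operatorname{grad}$.
Let $\Phi_s$ be the geodesic flow on the unit cotangent bundle $S^*M$, with generator $X$.
A distribution on $S^*M$ has a fiberwise Fourier series $a=\sum a_n$, in which $a_0$
is the fiberwise mean. The words {\em even} and {\em odd} refer to $\xi\mapsto-\xi$.
Recall \cite{gk} that $X=X_++X_-$, where the conjugate divergence-free vector fields $X_\pm$
shift Fourier degree by $\pm1$. In degree $n$, $X_-$ is the $\bar\partial$ operator of the $n$th power of the
canonical bundle. On $S^2$ it is therefore injective for $n>0$.

\begin{lem}\label{inj}
For any metric on $S^2$, an even flow-invariant distribution $a$ on $S^*M$ with $a_0=0$ is zero.
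\end{lem}
\begin{proof}
Invariance says that $X_-a_{n+2}=-X_+a_n$. Hence $a_2,a_4,\dots$ vanish in turn.
Apply the same argument to $\bar a$.
\end{proof}

We will work with families indexed by a sequence $\hbar\to0$. A family of smooth functions is
{\em tempered} if each of its $C^k$ norms is $O(\hbar^{-p})$ for some $p$, and {\em slow} if one $p$
works for all $k$. It is {\em negligible} if each $C^k$ norm is $O(\hbar^p)$ for every $p$.
The symbol $\equiv$ denotes equality modulo negligible terms. By interpolation, a tempered
family which is $O(\hbar^\infty)$ in $L^2$ is negligible. We use the standard semiclassical
calculus \cite{zworski}, including Weyl quantization $\Op$, wave-front sets $WF$, and defect measures.

Let $\rho=\rho_\hbar$ be real functions tending to $1$ in $C^\infty(M)$. A {\em two-point wave}
will mean a tempered family of complex functions $K$ on $M\times M$ such that
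$$K(x,x')=K(x',x),\qquad (\hbar^2\Delta_x+\rho(x))K\equiv0 .$$

\begin{lem}\label{jets}
If the restriction of a two-point wave to the diagonal is slow (respectively, negligible),
then so is the restriction of each of its derivatives.
\end{lem}
\begin{proof}
This is the holomorphic-differential argument of \cite{calabi}. Let $\mathscr C$ be the class in
question, which is stable under differentiation and under multiplication by $\hbar^{-1}$ or by slow functions.
Suppose that the derivatives of order less than $n$ restrict to elements of $\mathscr C$.
Use the same conformal coordinate on both factors. Since $\partial_z+\partial_{z'}$ is tangent to the diagonal,
every derivative of order $n$ restricts, modulo $\mathscr C$, to some
$\pm\partial_z^j\partial_{\bar z}^{n-j}K$. The equation disposes of $0<j<n$. The cases $j=0$ and $j=n$ are alike,
so take $j=n$.

If $n=1$, symmetry shows that $\partial_zK$ restricts to half the derivative of the restriction of $K$.
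If $n\geq2$, let $q$ be the restriction of $\partial_z^{n-1}\partial_{z'}K$. The equations in $x$ and $x'$ give
$\partial_{\bar z}q\in\mathscr C$, and $q\,dz^n$ is coordinate-independent modulo $\mathscr C$. A partition of unity now
gives a global $n$-differential, locally equal to $q\,dz^n$ modulo $\mathscr C$, whose $\bar\partial$ lies in $\mathscr C$.
As $\bar\partial$ is elliptic and injective, $q\in\mathscr C$.
\end{proof}

Our main analytic device is to regard $K$ as a state of two particles on a line, and to cut it in two
according to which particle is on the left. Take Fermi coordinates along a geodesic segment,
so that $g=G^2dt^2+dy^2$ on a thin immersed strip. In terms of the column
$\mathcal Ju=(u,\,G^{-1}\hbar\partial_tu)$, the equation $(\hbar^2\Delta+\rho)u=0$ reads
$$\hbar\partial_t\,\mathcal Ju=\mathcal A\,\mathcal Ju,\qquad
\mathcal A=\begin{pmatrix}0&G\\-\hbar^2\partial_yG\partial_y-G\rho&0\end{pmatrix}.$$
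Regard $\hat K(t,t')=(\mathcal J\otimes\mathcal J)K$ as a $\CC^4$-valued function of $(y,y')$, cut off near the
edges of the strip, and put
$$r=y-y',\qquad \bK(t)=\hat K(t,t),\qquad \bK^\pm=1_{\{\pm r>0\}}\bK .$$
Because $\mathcal A$ is a differential operator, away from the edges we have
\begin{equation}\label{cut}
(\hbar\partial_t-\mathcal A\otimes1-1\otimes\mathcal A)\bK^\pm
=\pm\big(f_0(t,y)\delta(r)+f_1(t,y)\delta'(r)\big)+O_{L^\infty}(\hbar^\infty),
\end{equation}
where $f_0$ and $f_1$ are linear in the derivatives of $K$ on the diagonal.

Let $\eta$ be dual to $y$. On compact subsets of $|\eta|<1$, the principal symbol of $\mathcal A$ has
simple eigenvalues $ih_\epsilon$, where $h_\epsilon=\epsilon G\sqrt{\rho-\eta^2}$ and $\epsilon=\pm1$. The usual
decoupling \cite{taylor} therefore applies. It gives $t$-dependent pseudodifferential operators in $y$,
with compactly supported symbols, such that
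$$Z_\epsilon(\hbar\partial_t-\mathcal A)\equiv(\hbar\partial_t-iH_\epsilon)Z_\epsilon$$
microlocally on a prescribed compact subset of $|\eta|<1$. On this set, $H_\epsilon$ is scalar with principal symbol $h_\epsilon$,
and $Z_\epsilon$ is a row whose principal symbol is a left eigenvector for $ih_\epsilon$. We take the principal symbol
of $H_\epsilon$ to be real everywhere. Fix two signs $\epsilon,\epsilon'$, and set
$$k(t,t')=\big(Z_\epsilon(t)\otimes Z_{\epsilon'}(t')\big)\hat K(t,t'),\qquad
u^\pm(t)=\big(Z_\epsilon(t)\otimes Z_{\epsilon'}(t)\big)\bK^\pm(t).$$
Then $u^++u^-=k(t,t)$. Away from the wave-front set of the right side of (\ref{cut}), each of $u^\pm$ is a microlocal solution of
\begin{equation}\label{evol}
\hbar\partial_tu\equiv i(H_\epsilon\otimes1+1\otimes H_{\epsilon'})u .
\end{equation}

Let $U(t)$ be the propagator of (\ref{evol}). Both $U(t)$ and its inverse are uniformly bounded on $L^2$.
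The associated classical flow $\kappa_t$ on $(y,\eta,y',\eta')$-space moves two points along geodesics of $\rho g$.
If $u$ is a microlocal solution near the trajectories issuing from the support of $a\in C_c^\infty$, Egorov's theorem gives
\begin{equation}\label{egorov}
\Op(a_t)u(t)\equiv U(t)\Op(a)u(0),
\end{equation}
where $a_t=a\circ\kappa_t^{-1}+O(\hbar)$ is supported in $\kappa_t(\operatorname{supp}a)$.
Thus the properties of being microlocally negligible, $o(1)$, or $O(1)$ in $L^2$ propagate along
trajectories, and can be tested after integrating in $t$. The same holds for $k(t,t')$ in each time
separately. Finally, $k$ is obtained from $K$ by an operator which is elliptic at
$$(\xi,\xi')=(h_\epsilon\,dt+\eta\,dy,\ h_{\epsilon'}\,dt'+\eta'\,dy').$$
Taking both covectors at the origin of our coordinates, we conclude:
\begin{itemize}
\item[$(*)$] if $u^+(0)$ and $u^-(0)$ are microlocally negligible (respectively, $o(1)$ in $L^2$) at
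$(0,\eta,0,\eta')$, then so is $K$ at $(\xi,\xi')$.
\end{itemize}

\begin{lem}\label{cross}
Let $K$ be a two-point wave which is slow on the diagonal. If $\xi,\xi'\in S^*_xM$ are linearly
independent, then $(\xi,\xi')\notin WF(K)$.
\end{lem}
\begin{proof}
Take the axis of the coordinates through $x$ in a generic direction, so that $|\eta|,|\eta'|<1$ and
$\eta+\eta'\neq0$. By Lemma \ref{jets}, $f_0$ and $f_1$ are slow, so the right side of (\ref{cut}) has
its wave-front set in $\eta+\eta'=0$. Hence $u^\pm$ solve (\ref{evol}) along a short trajectory through
$(0,\eta,0,\eta')$. The two geodesics cross transversely, so $r$ changes sign along this trajectory.
But $u^\pm$ is microlocally negligible where $\pm r<0$. It is therefore negligible along the whole
trajectory, and $(*)$ applies.
\end{proof}

\begin{lem}\label{simple}
If no geodesic of $(S^2,g)$ crosses itself transversely, then $g$ is Zoll.
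\end{lem}
\begin{proof}
Let $\mathscr U\subset S^*M$ consist of those $\xi$ whose geodesic ray contains a point conjugate to its
starting point. This set is open. It is non-empty, since otherwise the exponential map would be a covering.

Fix $\xi\in\mathscr U$, and use Fermi coordinates along a segment of its ray reaching beyond a conjugate point.
Two geodesics starting near $\xi$ are graphs $y_1(t)$ and $y_2(t)$. Their difference solves a
linear equation close to the Jacobi equation, so it has a zero by Sturm's separation theorem. If the two graphs are
arcs of the same geodesic, they must be tangent there, and so they coincide. Thus a small local
transversal to the flow at $\xi$ meets each orbit in at most one point.

By Poincar\'e recurrence, $\mathscr U$ therefore contains a periodic point. Near any periodic $\xi\in\mathscr U$,
of least period $\ell$, the return map is the identity. The return time is constant by the first variation formula,
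so $\Phi_\ell=\mathrm{id}$ near $\xi$. Now let $\xi'$ be in the closure of the interior of the fixed set of $\Phi_\ell$.
Then $d\Phi_\ell=\mathrm{id}$ at $\xi'$, so its Jacobi fields are periodic and $\xi'\in\mathscr U$. Its least period divides $\ell$, so
$\Phi_\ell=\mathrm{id}$ near $\xi'$ too. By connectedness, $\Phi_\ell=\mathrm{id}$ everywhere.

Every point is now a periodic point of $\mathscr U$, so the least period of any orbit is a period of all the others.
Hence the geodesics are closed and of equal length. They are simple by hypothesis, since a geodesic can never return
to a point with its velocity reversed.
\end{proof}

Now assume (b). Conformal coordinates depend continuously on the metric in the $C^\infty$ topology.
After pulling back by diffeomorphisms tending to the identity, we may therefore write the approximating metrics as
$\rho g$, with $\rho\to1$. The immersions $\phi$ then satisfy $|\phi|=1$ and $(\hbar^2\Delta+\rho)\phi=0$, where $\hbar\to0$
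because the areas tend to infinity. Elliptic estimates for vector-valued functions do not depend on the
number of components. Hence $K(x,x')=\phi(x)\cdot\phi(x')$ is a two-point wave, equal to $1$ on the diagonal.

Pass to a subsequence along which $\langle\Op(a)\phi,\phi\rangle\to\int a\,d\nu$ for all $a\in C_c^\infty(T^*M)$.
The measure $\nu$ lives on $S^*M$ and is flow-invariant. It is even because $\phi$ is real, and it projects to
$d\mu$ because $|\phi|=1$. By Lemma \ref{inj}, it is the Liouville measure.

It follows that $(\xi,-\xi)\in WF(K)$ for every $\xi\in S^*M$. Indeed, if $a$ is supported near $\xi$ and $a(\xi)=1$, then
$(\Op(a)\otimes\overline{\Op(a)})K$ restricts on the diagonal to $|\Op(a)\phi|^2$, whose integral has a positive limit.
Propagating in the first variable, we get $(\Phi_s\xi,-\xi)\in WF(K)$ for all $s$. By Lemma \ref{cross}, no geodesic
can cross itself transversely, and by Lemma \ref{simple}, $g$ is Zoll. Thus (b) implies (a).

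\bigskip

For the rest of the proof, $g$ is a Zoll metric of area $4\pi$. Its geodesics then have length $2\pi$ \cite{weinvol}.
The unoriented geodesics form a closed connected surface $\mathscr G$. Distinct geodesics can only meet transversely,
so their number of intersections is constant on the connected set of pairs of distinct points of $\mathscr G$.
In particular, {\em any two geodesics meet}. Also, the normal Jacobi field vanishing at $t=0$ vanishes again at $t=2\pi$.
By Sturm's theorem, {\em every non-zero normal Jacobi field changes sign in $(0,4\pi)$}.
These two facts yield the estimate on which our construction depends.

\begin{lem}\label{key}
Suppose that $\rho=1+O(\hbar^2)$ in $C^\infty$. Then no two-point wave with $\|K\|_{L^2(M\times M)}=1$ is
negligible on the diagonal.
\end{lem}
\begin{proof}
Suppose that $K$ is such a wave. Any defect measure of $K$ is a probability measure on $S^*M\times S^*M$,
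invariant under the flow of each factor. Since any two geodesics meet, we will have a contradiction if this measure
vanishes near each pair $(\xi,\xi')$ with a common base point. Lemma \ref{cross} leaves only $\xi'=\pm\xi$.

So take Fermi coordinates along the geodesic of $\xi$, for $t$ in a neighborhood of $[0,4\pi]$. Our pair corresponds to
a choice of $\epsilon,\epsilon'$ and to the origin of $(y,\eta,y',\eta')$-space, which is fixed by $\kappa_t$.
We may take $\rho=1$ in all principal symbols. By Lemma \ref{jets}, $f_0$ and $f_1$ are negligible, so $u^+$ and $u^-$
{\em each} solve (\ref{evol}) near the origin. By $(*)$, it suffices to show that they are microlocally $o(1)$ there.
We treat $u^+$; for $u^-$, replace $r$ by $-r$. Below, $\|\cdot\|$ is the $L^2$ norm in $(t,y,y')$ over $0\leq t\leq 4\pi$,
and $\varrho=1+|r|/\hbar$.

First we claim that
\begin{equation}\label{strip}
\|\varrho^{-1}\bK\|\to0 .
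\end{equation}
Put $F(x)^2=\int(|K|^2+|\hbar\nabla_xK|^2)\,d\mu(x')$, so that $F$ is bounded in $L^2(M)$. On a closed surface one has \cite{ktz}
$$\sup|u|\leq C\hbar^{-1/2}\big(\|u\|_{L^2}+\hbar^{-1}\|(\hbar^2\Delta+1)u\|_{L^2}\big).$$
Hence $K(x,\cdot)$ and $\hbar\partial_tK(x,\cdot)$ are bounded by $C\hbar^{-1/2}F(x)+O(\hbar^\infty)$. After a fixed cutoff, their
Fourier transforms in $x'$ are negligible outside a ball of radius $C_0/\hbar$. By Bernstein's inequality, each further derivative in $x'$
costs at most a factor $C_0/\hbar$, up to negligible terms. The Taylor polynomials of $\bK$ in $y'$ at $y'=y$ are negligible by
Lemma \ref{jets}. Apply Taylor's formula to the components of $\bK$, omitting their bounded factors $G^{-1}$. For each $n$, we get
$$|\bK|\leq C\hbar^{-1/2}F(t,y)\min\Big(1,\frac{(C_0|r|/\hbar)^n}{n!}\Big)+O_n(\hbar^\infty),$$
with $C$ independent of $n$. Thus $\limsup\|\varrho^{-1}\bK\|^2$ is at most a fixed multiple of
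$\int_0^\infty(1+s)^{-2}\min(1,(C_0s)^n/n!)^2ds$. Letting $n\to\infty$ proves (\ref{strip}).

Next, let $b_t$ be any bounded family of symbols with uniformly compact support. The kernel of
$P=\Op(b_t)(Z_\epsilon\otimes Z_{\epsilon'})$ is $O(\hbar^{-2}(1+\mathrm{dist}/\hbar)^{-p})$ for every $p$. The kernel of
$[P,1_{\{r>0\}}]$ only joins points where $r$ has opposite signs. By Schur's test,
$\varrho^{-1}P\varrho$ and $\varrho[P,1_{\{r>0\}}]\varrho$ are therefore uniformly bounded. With (\ref{strip}), this gives
\begin{equation}\label{tails}
\|\varrho^{-1}\Op(b_t)u^+\|\to0,\qquad
\big\|\varrho\big(\Op(b_t)u^+-1_{\{r>0\}}\Op(b_t)k(t,t)\big)\big\|\to0 .
\end{equation}
Since $k$ is bounded in $L^2(dt\,dt'dy\,dy')$, propagation in both times shows that $k(t,t)$ is microlocally $O(1)$ near the origin.
By (\ref{tails}) and (\ref{egorov}), so is $u^+$. Fix $a$ with small support and equal to $1$ near the origin, so that
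$v=\Op(a)u^+(0)$ is bounded in $L^2$.

We now bring in the conjugate points. The trajectory from $p=(y,\eta,y',\eta')$ consists of two copies of the same
unoriented geodesic when $y=y'$ and $\epsilon\eta=\epsilon'\eta'$. Hence
$$r\circ\kappa_t(p)=J_1(t,p)\,(y-y')+J_2(t,p)\,(\epsilon\eta-\epsilon'\eta'),$$
where the $J_i$ are smooth and the $J_i(\cdot,0)$ are a basis of normal Jacobi fields. As $c$ ranges over the smooth
positive functions on $[0,4\pi]$, the vectors $\int c\,(J_1,J_2)(t,0)\,dt$ fill out an open convex cone in $\RR^2$.
This cone contains $0$, since a separating functional would give a non-zero Jacobi field of one sign.
Choose such a $c$, and let $c(\cdot,p)$ be its $L^2$ projection onto the orthogonal complement of
$J_1(\cdot,p)$ and $J_2(\cdot,p)$. For $p$ near $0$, we then have
\begin{equation}\label{balance}
c(t,p)>0,\qquad\int_0^{4\pi}c(t,p)\;r\circ\kappa_t(p)\,dt=0 .
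\end{equation}

By Egorov's theorem, $U(t)^*\Op(b)U(t)=\Op(w_t\cdot b\circ\kappa_t)+O(\hbar)$, where the smooth positive factor $w_t$ comes from
the non-self-adjoint part of the generator. Take a real cutoff $\chi$ with $\chi(0)=1$, supported in the interior of the set where $a=1$ and
(\ref{balance}) holds. Define $b_t$ by $b_t\circ\kappa_t=\chi\sqrt{c(t,\cdot)/w_t}$, and put
$$\zeta(t)=\Op(b_t)u^+(t)\equiv\Op(b_t)U(t)v .$$
Since $\Op(b_t)\,r\Op(b_t)=\Op(rb_t^2)+O(\hbar)$, we obtain from (\ref{balance})
$$\int r|\zeta|^2\,dt\,dy\,dy'=\Big\langle\Op\Big(\chi^2\!\int_0^{4\pi}c\;r\circ\kappa_t\,dt\Big)v,v\Big\rangle+O(\hbar)=O(\hbar).$$
By the second part of (\ref{tails}), the region $r<0$ contributes only $o(\hbar)$ to the left side. Hence
$\int|r||\zeta|^2\leq C\hbar$. By the first part of (\ref{tails}), the mass of $\zeta$ in $|r|\leq R\hbar$ tends to zero for each
fixed $R$. Therefore $\limsup\|\zeta\|^2\leq C/R$ for every $R$, and $\|\zeta\|\to0$. As $b_t(0)>0$, this shows that
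$u^+$ is microlocally $o(1)$ at the origin.
\end{proof}

We next construct minimal spheres to all orders in $1/m$, by Weinstein's averaging method \cite{weinclus}.
From now on, $\hbar^{-2}=m(m+1)$ and $N=2m+1$. Let $\Psi^j$ denote the classical, $m$-independent pseudodifferential operators of order $j$,
and let $\sigma(P)$ be the principal symbol of $P$, restricted to $S^*M$. An operator is {\em real} if it preserves real functions.
The symbols of real operators are those with $\sigma(-\xi)=\overline{\sigma(\xi)}$. Let $\av{a}$ denote the average of $a$ over the
geodesic flow. Since this flow is a circle action, $Xb=a$ has a smooth solution whenever $a$ is smooth and $\av a=0$.

We need the following standard facts \cite{dg,weinclus,cdv}. One can write
$$-\Delta=A(A+1)+Q,$$
where $A\in\Psi^1$ and $Q\in\Psi^0$ are real functions of $\Delta$, and $A$ has symbol $|\xi|$ and non-negative integer spectrum.
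For large $m$, the space $E_m=\ker(A-m)$ has dimension $N$. Let $\Pi=\Pi_m$ be the orthogonal projection onto it.
\begin{itemize}
\item If $P\in\Psi^j$, then $\sum_m\Pi_mP\Pi_m=\frac1{2\pi}\int_0^{2\pi}e^{isA}Pe^{-isA}ds$ lies in $\Psi^j$, commutes with $A$, and
has symbol $\av{\sigma(P)}$. In particular, $\Pi P\Pi\equiv0$ implies $\av{\sigma(P)}=0$.
\item If the orders of $P_1$ and $P_2$ add up to zero, then $\frac{4\pi}{N}(P_1\Pi P_2^*)(x,x)$ has a complete asymptotic
expansion in $C^\infty(M)$ in powers of $1/m$, with leading term $(\sigma(P_1)\overline{\sigma(P_2)})_0$.
\end{itemize}
The second fact is the usual expansion of the wave kernel at $s=0$. It applies because the geodesics are simple, so that
$(P_1e^{isA}P_2^*)(x,x)$ is singular only when $s\in2\pi\ZZ$.

\begin{lem}\label{radon}
The map $a\mapsto\av{a_0}$ is a bijection of the space of smooth, real, even, flow-invariant functions on $S^*M$.
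If a smooth real function $w$ on $M$ is orthogonal to every $f\in C^\infty(M,\RR)$ with $\av f=0$, then $w=a_0$ for some such $a$.
\end{lem}
\begin{proof}
These $a$ are just the functions on $\mathscr G$. The map $a\mapsto a_0$ is the Radon transform of the incidence relation
$S^*M/\pm\subset M\times\mathscr G$, and its adjoint is $f\mapsto\av f$. A non-zero covector on $M$ is conormal to exactly one geodesic.
Thus the punctured conormal bundle of the incidence relation projects diffeomorphically to $T^*M\setminus0$.
This is the Bolker condition, under which the normal operator $a\mapsto\av{a_0}$ is an elliptic pseudodifferential operator
on $\mathscr G$ \cite[Chapter VI]{gs}. It is self-adjoint, and it is injective by Lemma \ref{inj}, so it is bijective.
Given $w$, choose $a$ with $\av{a_0}=\av w$. Then $f=w-a_0$ has $\av f=0$. It is orthogonal to both $w$ and $a_0$, and so vanishes.
\end{proof}

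By a {\em series} we mean a family of real functions on $M$ with a $C^\infty$ asymptotic expansion $\sum_{j\geq0}m^{-j}f_j$.

\begin{lem}\label{formal}
There are a series $W$, with $\av{W_0}=\sigma(Q)$, and a real operator $B\in1+\Psi^{-1}$, such that
$$LB\Pi\equiv0,\qquad\mbox{where}\quad L=\Delta+m(m+1)+W .$$
Given any such pair, let $v$ be a smooth real odd function on $S^*M$ for which $Xv$ is a function on $M$. Then there are
a series $f$ and a real $P\in\Psi^{-1}$ with $\sigma(P)=v/2i$ such that $LP\Pi\equiv fB\Pi$.
\end{lem}
\begin{proof}
Powers of $m$ can be replaced by powers of $A$ placed next to $\Pi$. Moreover,
$(\Delta+m(m+1))P\Pi=([\Delta,P]-PQ)\Pi$, and $[\Delta,P]$ has symbol $2iX\sigma(P)$.

Start with $B=1$ and $W=0$. Suppose inductively that $LB\Pi=R\Pi$ for a real $R\in\Psi^{-j}$; initially $R=-Q$.
Since $\Pi B^*R\Pi=\Pi B^*LB\Pi$ is self-adjoint, $\av{\sigma(R)}$ is real. Since $R$ is a real operator, this average is also even.
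By Lemma \ref{radon}, there is a real function $W_j$ on $M$ with $\av{\sigma(R)+W_j}=0$. Solve $2iXb=-\sigma(R)-W_j$, with
$b(-\xi)=\overline{b(\xi)}$. Add $m^{-j}W_j$ to $W$, and add to $B$ a real operator of order $-j-1$ with symbol $b$.
The new error lies in $\Psi^{-j-1}$, and asymptotic summation proves the first claim.

For the second, start with $f=Xv$ and any real $P$ with the given symbol. Then $(LP-fB)\Pi\equiv R\Pi$ with $R$ real of order $-1$.
At each stage, $\Pi B^*R\Pi\equiv-\Pi B^*fB\Pi$ is self-adjoint. So $\av{\sigma(R)}$ is real and even, and we can
lower the order of $R$ exactly as before.
\end{proof}

Apply $\sqrt{4\pi/N}\,B$ to a real orthonormal basis of $E_m$, and regard the result as a column vector $\phi:M\to\RR^N$.
Then $L\phi\equiv0$, and $w=|\phi|^2$ is a series with leading term $1$. Matrices will carry the Hilbert-Schmidt norm; since $N=O(m)$,
the choice among the usual norms does not affect what is tempered or negligible.

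The $1$-form $*(\phi\,d\phi^T-d\phi\,\phi^T)$ is the familiar conserved current of harmonic map theory \cite{helein}.
Its exterior derivative is negligible, because $L\phi\equiv0$. Since $H^1(S^2)=0$, there is a tempered
$\omega:M\to\mathfrak{so}(N,\RR)$ with
\begin{equation}\label{omega}
d\omega\equiv*(\phi\,d\phi^T-d\phi\,\phi^T).
\end{equation}
In a conformal coordinate $z=x+iy$, with $*dx=dy$, this gives
$$(\omega_{xx}+\omega_{yy})\phi\equiv w_x\phi_y-w_y\phi_x\equiv2(\omega_x\phi_x+\omega_y\phi_y).$$
Consequently,
\begin{equation}\label{magic}
L(\omega\phi)\equiv2*(dw\wedge d\phi).
\end{equation}

\begin{lem}\label{unit}
The operator $B$ of Lemma \ref{formal} can be chosen so that $|\phi|^2\equiv1$.
\end{lem}
\begin{proof}
Suppose that $w=1+m^{-k}w_k+\cdots$, with $k\geq1$. Let $v,P,f$ be as in Lemma \ref{formal}, and form $\psi:M\to\RR^N$ from $P$ as $\phi$
was formed from $B$. Then $L\psi\equiv f\phi$. Since $\omega$ is skew, (\ref{magic}) gives
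$$0=\int f\phi\cdot\omega\phi\,d\mu\equiv\int\psi\cdot L(\omega\phi)\,d\mu\equiv2\int\psi\cdot dw\wedge d\phi .$$
The operator $u\mapsto*(dw_k\wedge du)$ has symbol $\pm(X_+-X_-)w_k$. Thus the coefficient of $m^{-k}$ on the right is a non-zero multiple of
$\int_{S^*M}v\,(X_+-X_-)w_k$. Integrating by parts, we find that
\begin{equation}\label{orth}
\int w_k\operatorname{Im}(X_-v_1)\,d\mu=0 .
\end{equation}

Now let $h$ be any smooth real function on $M$ with $\av h=0$. Solve $Xu=h$ with $u$ real and odd, so that $h=2\operatorname{Re}(X_-u_1)$.
As in \cite{pu}, consider the fiberwise Hilbert transform $v=i\sum\operatorname{sgn}(n)u_n$. It is real and odd, and
$(Xv)_n=i\operatorname{sgn}(n)(Xu)_n=0$ for $n\neq0$. So (\ref{orth}) applies to $v$, and says that $\int w_kh\,d\mu=0$.

By Lemma \ref{radon}, $w_k=a_0$ for a real, even, invariant $a$. By averaging, choose a real $S\in\Psi^{-k}$ with symbol $a$ which commutes with $A$.
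Replacing $B$ by $B(1-S/2)$ preserves $LB\Pi\equiv0$ and removes $w_k$. Now iterate, and sum asymptotically.
\end{proof}

With this choice, $\phi$ has three further properties, each valid along any sequence of values of $m$.
\begin{itemize}
\item[(i)] $\int\phi\phi^Td\mu=\frac{4\pi}N(1+O(1/m))$ in operator norm. Hence a constant matrix $C$ with $C\phi\equiv0$ is negligible.
\item[(ii)] If $u:M\to\CC^N$ is tempered and $Lu\equiv0$, then $u\equiv C\phi$ for a tempered constant matrix $C$.
\item[(iii)] If $C$ is a tempered constant matrix with $\phi^TC\phi\equiv0$, then $C+C^T\equiv0$.
\end{itemize}
Indeed, (i) holds because $B\in1+\Psi^{-1}$. Since $W$ and $Q$ are bounded, $L$ has exactly $N$ eigenvalues in $(-m,m)$ for large $m$.
The components of $\phi$ are negligibly close to the corresponding spectral subspace, and by (i) their projections form a
nearly orthogonal basis of it. This gives (ii). If (iii) failed, we would have $|C+C^T|\geq m^{-p}$ along a subsequence.
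By (i), normalizing $\phi(x)^T(C+C^T)\phi(x')$ in $L^2$ would then produce a two-point wave, with $\rho=1+\hbar^2W$, contradicting Lemma \ref{key}.

\bigskip

It remains to correct $\phi$ to an exact solution. The Jacobi operator of a minimal sphere has a large kernel, so it is
not convenient to do this directly. We will instead lift $\phi$ to Calabi's twistor space, where the problem turns out to be unobstructed.

\begin{lem}\label{lift}
After adding a constant to $\omega$ and making negligible changes in $\phi$ and $\omega$, we have
$$|\phi|=1,\qquad\omega\phi=0,\qquad\omega^2=-1+\phi\phi^T,\qquad\omega\,d\phi\equiv*d\phi .$$
\end{lem}
\begin{proof}
By (\ref{magic}) and Lemma \ref{unit}, $L(\omega\phi)\equiv0$. By (ii), $\omega\phi\equiv C\phi$ for a real constant $C$. By (iii), we may take $C$ to be skew.
Subtracting it from $\omega$ gives $\omega\phi\equiv0$. Differentiating this and using (\ref{omega}) gives $\omega\,d\phi\equiv*d\phi$.
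Hence $\omega\,d\omega\equiv d\phi\,\phi^T$, and adding the transpose yields $d(\omega^2-\phi\phi^T)\equiv0$.
So $1+\omega^2-\phi\phi^T$ is, modulo negligible terms, a constant matrix which kills $\phi$. By (i), it is negligible.

To make the algebraic relations exact, first replace $\phi$ by $\phi/|\phi|$. Then replace $\omega$ by
$\omega'(\phi\phi^T-\omega'^2)^{-1/2}$, where $\omega'=(1-\phi\phi^T)\omega(1-\phi\phi^T)$.
\end{proof}

Let $\CC^N=V_1\oplus V_0\oplus V_{-1}$ be the decomposition into eigenbundles, with $\omega=ij$ on $V_j$. Then $V_0=\CC\phi$,
the bundle $V_1$ is isotropic of rank $m$, and $\phi_{\bar z}$ lies in $V_1$ up to a negligible error.
The trivial bundle with fiber $\fg=\mathfrak{so}(N,\CC)$ splits accordingly as $\bigoplus_{j=-2}^2\fg_j$, where $\fg_jV_k\subset V_{j+k}$.
These summands are orthogonal for the Hermitian inner product, and the trace form pairs $\fg_j$ with $\fg_{-j}=\overline{\fg_j}$.
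The even summands kill $\phi$, while $\fg_{\pm1}=\{u\phi^T-\phi u^T:u\in V_{\pm1}\}$. Subscripts on matrices will now denote components in this splitting.

Write the trivial connection as $d=\nabla+\alpha$, where $\nabla$ preserves each $V_j$ and $\alpha$ is a real $\fg$-valued $1$-form with $\alpha_0=0$.
Then $d\omega=-i\sum j\alpha_j$ and $d\phi=\alpha\phi$. So (\ref{omega}) and Lemma \ref{lift} give
\begin{equation}\label{alpha}
\alpha_{\pm2}\equiv0,\qquad\alpha_{-1}^{0,1}\equiv0,\qquad\alpha_1^{1,0}\equiv0 .
\end{equation}
Conditions (\ref{horiz}) for $V_1$ would say precisely that $\alpha$ is a section of
$$\mathfrak W=(\Lambda^{1,0}\otimes\fg_{\geq-1})\oplus(\Lambda^{0,1}\otimes\fg_{\geq0}).$$
We will therefore look for a nearby {\em flat} connection $\nabla+\beta$ with $\beta$ in $\mathfrak W$. The relevant linear operator is
$$\mathcal S:\Gamma(\mathfrak W)\oplus\fg\to\Omega^2(\fg_{\geq-1}),\qquad
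\mathcal S(\theta,C)=(d\theta+C\,d\mu)_{\geq-1},$$
where $C$ denotes a constant matrix.

\begin{lem}\label{inverse}
For large $m$, $\mathcal S$ has a right inverse whose norm from $H^k$ to $H^{k+1}\oplus\fg$ is bounded, for each $k\geq 0$, by a power of $m$.
\end{lem}
\begin{proof}
Identify $2$-forms with functions by means of $d\mu$. Apart from a term of finite rank, $\mathcal S\mathcal S^*$ is a differential operator
with tempered coefficients. Its principal symbol is $|\xi|^2/2$ on $\fg_{-1}$ and $|\xi|^2$ on $\fg_{\geq0}$.
For a section $Y$ of $\fg_{\geq-1}$, the component $(\Delta Y)_{-2}$ is a tempered first-order expression in $Y$. The elliptic estimates for the
scalar Laplacian, with interpolation, therefore give
$$\|Y\|_{H^{k+2}}\leq m^{p_k}\big(\|\mathcal S\mathcal S^*Y\|_{H^k}+\|Y\|_{L^2}\big).$$
So $\mathcal S^*(\mathcal S\mathcal S^*)^{-1}$ will serve, provided that the lowest eigenvalue of $\mathcal S\mathcal S^*$ is at least some power of $1/m$.

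If it is not, then it is $O(m^{-\infty})$ along a subsequence, and the corresponding normalized eigensections are tempered.
Take their complex conjugates and integrate by parts using the trace form. We obtain tempered sections $Y$ of $\fg_{\leq1}$, with $\|Y\|_{L^2}=1$, such that
\begin{equation}\label{coker}
(Y_z)_{\leq0}\equiv0,\qquad(Y_{\bar z})_{\leq1}\equiv0,\qquad\int Y\,d\mu\equiv0 .
\end{equation}
Since $\fg_2$ kills $\phi$, we have $(Y\phi)_{\bar z}\equiv Y\phi_{\bar z}$. Since $\fg_{\geq1}$ kills $V_1$, we then have
$(Y\phi)_{z\bar z}\equiv Y\phi_{z\bar z}$. Hence $L(Y\phi)\equiv0$. As $\phi\cdot Y\phi=0$, properties (ii) and (iii) give a tempered
constant $C\in\fg$ such that $Y'=Y-C$ satisfies $Y'\phi\equiv0$. This means that $Y'_{\pm1}\equiv0$.

Now expand $dY=\nabla Y'+[\alpha,Y']$, using (\ref{alpha}). The first two conditions of (\ref{coker}) become
$$\nabla Y'_{-2}\equiv0,\qquad\nabla Y'_0\equiv0,\qquad[\alpha_{-1},Y'_0]+[\alpha_1,Y'_{-2}]\equiv0,\qquad[\alpha_1,Y'_0]\equiv0 .$$
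Their sum says that $d(Y'_0+Y'_{-2})\equiv0$. But $Y'_0+Y'_{-2}$ kills $\phi$, so it is negligible by (i).
Thus $Y\equiv C_{\leq1}$, and $\|Y\|_{L^2}^2\equiv\langle\int Y\,d\mu,C\rangle\equiv0$. This is a contradiction.
\end{proof}

\begin{lem}\label{exact}
For large $m$, there is a conformal harmonic map $\tilde\phi:M\to S^{2m}$ with $\tilde\phi\equiv\phi$.
\end{lem}
\begin{proof}
Put $\gamma^\circ=-\alpha_{-2}-\alpha_{-1}^{0,1}\equiv0$, and let $\gamma=\gamma^\circ+\theta$ with $\theta\in\Gamma(\mathfrak W)$.
Then $d+\gamma=\nabla+\beta$, where $\beta=\alpha+\gamma$ is a section of $\mathfrak W$. Its curvature
$$F=d\gamma+\gamma\wedge\gamma=F_\nabla+d^\nabla\beta+\beta\wedge\beta$$
automatically takes values in $\fg_{\geq-1}$. Consider the equation
$$\mathcal S(\theta,C)=-(d\gamma^\circ+\gamma\wedge\gamma)_{\geq-1}.$$
Applying the right inverse of Lemma \ref{inverse} to the right side defines a self-map of $H^2\oplus\fg$.
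Since $H^2$ is an algebra, this map is a contraction of the ball of radius $m^{-p}$, for a suitable fixed $p$ and all large $m$.
Its fixed point solves the equation and has norm $O(m^{-\infty})$. The right inverse gains a derivative, so by induction $\theta$ is smooth
and negligible. We have thus arranged that
$$\gamma\equiv0,\qquad F=-C_{\geq-1}\,d\mu .$$

We claim that $C=0$. Let $h(\vartheta)$ be parallel transport for $d+\gamma$ from the north pole to the south pole along the meridian of longitude
$\vartheta$. Up to sign, $h'(\vartheta)$ is the integral along this meridian of $\iota_{\partial_\vartheta}F$, multiplied on each side by a parallel transport.
These transports are $1+O(\sup|\gamma|)$ in operator norm. Since $\oint h'\,d\vartheta=0$, it follows that
$$\Big|\int F\Big|\leq O(m^{-\infty})\int|F|\leq O(m^{-\infty})|C| .$$
On the other hand, $C_{\geq-1}\phi=C\phi$, so (i) gives
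$$\Big|\Big\langle\int F,\,C\Big\rangle\Big|=\int|C_{\geq-1}|^2d\mu\geq\int|C\phi|^2d\mu\geq\frac{2\pi}N|C|^2 .$$
Hence $C=0$ for large $m$, and $d+\gamma$ is flat.

As $M$ is simply connected, $\gamma=\tau^{-1}d\tau$ for a map $\tau:M\to SO(N,\CC)$ with $\tau\equiv1$. For a section $s$ of $V_1$, we have
$d(\tau s)=\tau(\nabla s+\beta s)$. Since $\beta$ lies in $\mathfrak W$, the isotropic bundle $V=\tau V_1$ satisfies (\ref{horiz}) exactly.
The real unit vector $\tilde\phi$ orthogonal to $V$ and close to $\phi$ is the required map.
\end{proof}

From $|\tilde\phi|=1$ and $L\tilde\phi\equiv0$, we get $|d\tilde\phi|^2\equiv m(m+1)+W$. The metric induced by $\tilde\phi$ is therefore
\begin{equation}\label{induced}
\tfrac12|d\tilde\phi|^2g\equiv\tfrac12\big(m(m+1)+W\big)\,g .
\end{equation}
So $\tilde\phi$ is a minimal immersion for large $m$, and by (i) its image lies in no proper linear subspace. This already proves that (a) implies (b).
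To obtain (c), we need the exact area.

\begin{lem}\label{area}
For large $m$, the area of $\tilde\phi$ is $2\pi m(m+1)$.
\end{lem}
\begin{proof}
The area is $-2\pi\deg V$, and so lies in $2\pi\ZZ$. By (\ref{induced}), it suffices to show that $W_0$ has mean zero.
This mean equals the mean $\bar q$ of $\sigma(Q)$. Let $A^\circ$ and $E_m^\circ$ be the analogues of $A$ and $E_m$ for the unit round sphere.
Both heat traces are $t^{-1}+\frac13+o(1)$ as $t\to0$. Computing their difference from $-\Delta=A(A+1)+Q$ gives
$$\bar q=\sum_m(\dim E_m-\dim E_m^\circ).$$

By \cite[Appendix B]{abhs}, there is a diffeomorphism between the two unit cotangent bundles which identifies their contact forms,
and hence their geodesic flows. Leichtnam, Nest, and Tsygan \cite{lnt} show that such a map is quantized by a Fourier integral operator $\mathcal F$,
unitary modulo smoothing operators, of index $\int_\Sigma\hat A(\Sigma)e^{c/2}$. Here $\Sigma$ is the closed $4$-manifold obtained by gluing the two
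cotangent disk bundles, with opposite orientations. The class $c\in H^2(\Sigma,\RR)$ restricts on each half, up to sign, to the first Chern class of the
symplectic manifold $T^*S^2$, which is zero. Since $H^1(S^*M,\RR)=0$, the Mayer-Vietoris sequence gives $c=0$.
The signature of $\Sigma$ vanishes by Novikov additivity. Thus $\mathcal F$ has index zero.

By Egorov's theorem, $A\mathcal F=\mathcal F(A^\circ+R)$ modulo smoothing operators, with $R\in\Psi^0$. Since $e^{2\pi iA}=e^{2\pi iA^\circ}=1$, the
average of $\sigma(R)$ over the round geodesic flow is an integer constant $k$. Then $\sigma(R)-k$ is a derivative along that flow.
Multiplying $\mathcal F$ by the exponential of a suitable operator of order zero, we may therefore assume that $\sigma(R)=k$. Now
$$\frac1{2\pi}\int_0^{2\pi}e^{-isA}\mathcal Fe^{is(A^\circ+k)}ds$$
differs from $\mathcal F$ by a compact operator, and maps each $E^\circ_m$ into $E_{m+k}$. Being Fredholm, it does so isomorphically for large $m$,
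whence $k=0$. Its index is then $-\bar q$, so $\bar q=0$.
\end{proof}

Finally, we invoke Barbosa's description \cite{barbosa} of the full minimal immersions $S^2\to S^{2m}$ of the least possible area $2\pi m(m+1)$.
For such an immersion, $V$ is spanned by a rational normal curve of degree $2m$ and its first $m-1$ derivatives.
Write this curve as $T\bc$, with $T\in GL(N,\CC)$. Isotropy of $V$ implies that $T\bc(z)\cdot T\bc(w)$ vanishes to order $2m$ along $z=w$.
Having degree at most $2m$ in each variable, this polynomial is a multiple of $(z-w)^{2m}$. After multiplication by a scalar, $T$ thus belongs to $SO(N,\CC)$.
Calling this matrix $T_m$, we can rewrite (\ref{induced}) as
$$g_{T_m}\equiv\Big(1+\frac{W}{m(m+1)}\Big)\,g .$$
So (a) implies (c), and the theorem is proved.

\bigskip

Several questions remain. First, the theorem gives no criterion, in terms of the matrices $T_m$ alone, for $g_{T_m}$ to converge smoothly.
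Conjugating the irreducible representation of $\mathfrak{sl}(2,\CC)$ by $T_m$ gives three matrices satisfying a quadratic relation.
It is natural to guess that these quantize the double cover, in the affine quadric, of the totally real surface of \cite{lmzoll}.
Second, we have controlled only the middle of the Toda chain. For docile metrics, does the whole chain converge to the Einstein-Weyl
space-time of \cite{lmew,lmbranch}, with the scattering map appearing at its ends? Finally, $g_T$ depends only on the class of $T$ in the
contractible space $SO(2m+1)\backslash SO(2m+1,\CC)$. This does not show that the space of Zoll metrics is connected, since paths in these spaces
need not obey uniform $C^k$ bounds. Finding paths which do would be one way to attack that old problem.

\end{document}
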